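\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{remar}[prop]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\rK}{\mathrm K}
\newcommand{\rN}{\mathrm N}
\newcommand{\NK}{\mathrm{NK}}
\newcommand{\KH}{\mathrm{KH}}
\newcommand{\Db}{\mathrm D^b}
\newcommand{\Ch}{\mathrm{Ch}^b}
\newcommand{\Coh}{\mathrm{Coh}}
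\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Res}{\mathrm{Res}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\title{The nonconnective theorem of the heart for dg-categories of countable type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the nonconnective theorem of the heart, conjectured by B.~Antieau, D.~Gepner and J.~Heller, for all bounded t-structures on $\bbC$-dg-categories of countable type. No finiteness condition is imposed on the heart. In particular, M.~Schlichting's conjecture on the vanishing of negative K-groups holds for the heart of every bounded t-structure on the derived category of a complex variety. The key step is K-regularity of the heart, which we deduce from its stability under infinitesimal automorphisms of the ground field.
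\end{abstract}

\maketitle

\section{Introduction}

A bounded t-structure expresses every object of a stable category $\cC$ as an iterated extension of shifted objects of an abelian category, its heart $\cA$. By Barwick's theorem of the heart \cite{Bar}, the two categories have the same connective K-theory. Negative K-groups are harder to compare. Schlichting \cite{Sch} conjectured that $\rK_n(\cA)=0$ for $n<0$ for any small abelian category. Antieau, Gepner and Heller \cite{AGH} call this Conjecture A and add two more: that $\rK_n(\cC)=0$ for $n<0$ (Conjecture B), and that $\rK(\cA)\to\rK(\cC)$ is an equivalence of nonconnective spectra (Conjecture C). They prove these statements when $\cA$ is noetherian, and extend the vanishing to stably coherent hearts.

In full generality Conjecture B was disproved by Neeman \cite{Nee}, and Conjecture C by Ramzi, Sosnilo and Winges \cite{RSW}. Efimov \cite{Efi} showed that Conjecture C fails even for dg-categories over a field. These counterexamples leave open the case of the categories of algebraic geometry, which carry many non-noetherian t-structures. In this paper, we settle Conjecture C for such categories over $\bbC$.

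We say that a $k$-dg-category is \emph{of countable type} if it is generated, as a thick subcategory, by a countable set of objects whose graded Hom-spaces have at most countable dimension over $k$. Examples are smooth proper dg-categories, perfect complexes over finitely generated algebras, and $\Db\Coh(X)$ for a variety $X$. Our main result is the following (cf. Section~\ref{secproof} and Corollary~\ref{varieties}).

\begin{theo}\label{main}
Let $k$ be an uncountable field of characteristic $0$ and $\cC$ a triangulated $k$-dg-category of countable type. Let $\cA$ be the heart of an arbitrary bounded t-structure on $\cC$. Then

a) the map $\rK(\cA)\to\rK(\cC)$ is an equivalence of nonconnective spectra;

b) both $\cA$ and $\cC$ are K-regular;

c) the groups $\rK_n(\cA)\simeq\rK_n(\cC)$ are torsion for all $n<0$;

d) these groups vanish if $\cC$ is $\Db\Coh(X)$ for a separated $k$-scheme $X$ of finite type, or a semiorthogonal component of such a category.
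\end{theo}

For general hearts the closest earlier work is \cite{Efi}. Efimov proves that $\rK_n(\cA)\to\rK_n(\cC)$ is bijective for $n\ge -2$ and injective for $n=-3$, and that this range is optimal. He also proves the theorem of the heart in all degrees for Weibel's homotopy K-theory $\KH$. We rely on the latter theorem, which reduces a) to b). Part b) rests on the following statement, in which no t-structure appears.

\begin{theo}\label{descend}
Let $k$ be an uncountable field of characteristic $0$ and $\cC$ a triangulated $k$-dg-category of countable type. Let $\cD$ be either $\cC$, or $\Db(\cE)$ for an arbitrary exact subcategory $\cE\subset\cC$. Then for all $n\in\bbZ$ and $p\ge0$
\[
\NK_{n+1}(\cD[s_1,\dots,s_p])=0\quad\Longrightarrow\quad\NK_n(\cD[s_1,\dots,s_p])=0 .
\]
\end{theo}

The idea that transcendental scalars propagate the vanishing of Nil-groups to lower degrees is due to Corti\~nas, Haesemeyer, Walker and Weibel. They used it to answer Bass' question for commutative algebras essentially of finite type over large fields (\cite{CHWW}, Corollary 6.7; see also \cite{Gub}). Such an algebra reduces to one defined over a small subfield. The category $\cC$ is also defined over a small subfield, but in general a heart is not (Remark~\ref{wild}), and we have no way to extend it along a field extension. What we use instead is that an \emph{infinitesimal} automorphism of $k$ turns an object into an iterated self-extension of that object. It therefore preserves every extension-closed subcategory. A residue computation shows that this is enough.

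\subsubsection*{Structure of the paper}

Section 2 collects the results on t-structures that we quote, and shows that Nil-groups vanish in high degrees. In Section 3, we attach to a dg-category its category of families over the formal disc and compute a residue. In Section 4, we construct such families from derivations of the ground field, first for $\cC$ and then for its exact subcategories. Section 5 contains the proofs of Theorem~\ref{descend} and of parts a)--c) of Theorem~\ref{main}. In the last section, we treat varieties, extend Quillen's d\'evissage and localization theorems to negative degrees, and describe what remains outside the scope of the method.

\subsubsection*{Conventions}

The field $k$ always has characteristic $0$. Unless they are categories of modules or of ind-objects, dg-categories are essentially small. We consider them up to Morita equivalence and identify them with idempotent-complete linear stable $\infty$-categories \cite{Cohn}. ``Triangulated'' means pretriangulated and idempotent-complete, and tensor products are taken in this setting, over $k$ unless indicated otherwise. For a commutative $k$-algebra $R$ we write $\cD\otimes R=\cD\otimes\Perf(R)$. The notation $\cD[t]=\cD\otimes_\bbQ\bbQ[t]$ makes sense for any $\bbQ$-linear $\cD$, and agrees with $\cD\otimes k[t]$ when $\cD$ is $k$-linear. The same goes for several variables and for Laurent polynomials.

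By $\rK$ we denote nonconnective K-theory. It commutes with filtered colimits, sends exact sequences of dg-categories to fiber sequences, and has natural external products (\cite{BGT1}, \cite{BGT2}). Exact sequences are preserved by tensor products. The class of a unit $u\in R$ in $\rK_1(R)$ is written $\{u\}$. We put
\[
\NK_n(\cD)=\ker\big(\rK_n(\cD[t])\xrightarrow{t\mapsto0}\rK_n(\cD)\big),
\]
and write $\rN^j\rK_n$ for the $j$-fold iterate of this construction. We call $\cD$ \emph{K-regular} if $\NK_n(\cD[s_1,\dots,s_p])=0$ for all $n\in\bbZ$ and $p\ge 0$. In that case $\rK(\cD)\to\rK(\cD[s_1,\dots,s_p])$ is an equivalence for all $p$, and hence so is $\rK(\cD)\to\KH(\cD)$.

An \emph{exact subcategory} of $\cC$ is a strictly full additive subcategory $\cE\subset H^0(\cC)$ which is closed under extensions and satisfies $\Hom(M,N[i])=0$ for $M,N\in\cE$ and $i<0$. It is an exact category whose conflations are the sequences that extend to distinguished triangles (\cite{Pos}, Section A.8). We call it an \emph{abelian subcategory} if it is abelian and every short exact sequence is a conflation. Hearts and their Serre subcategories are examples. By $\Db(\cE)$ we mean the triangulated envelope of the dg-quotient \cite{Dri} of the category $\Ch(\cE)$ of bounded complexes by the acyclic ones. All K-theoretic notions for $\cE$ refer to $\Db(\cE)$.

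\section{K-theory and bounded t-structures}

In this section, we state the comparison theorems that will be used below and deduce the vanishing of Nil-groups in high degrees.

Let $\cD$ be a small stable $\infty$-category with a bounded t-structure and heart $\cA$. We say that an exact functor $\cB\to\cA$ of small abelian categories is a \emph{d\'evissage} if it is fully faithful and its image generates $\cA$ by extensions.

\begin{theo}[\cite{Bar}, Theorem 6.1; \cite{Qui}, \S5, Theorem 4]\label{BQ}
For $n\ge0$, the map $\rK_n(\cA)\to\rK_n(\cD)$ is an isomorphism, and so is the map $\rK_n(\cB)\to\rK_n(\cA)$ induced by a d\'evissage.
\end{theo}

\begin{theo}[\cite{AGH}, Theorems 1.1, 1.2]\label{AGH}
One has $\rK_{-1}(\cD)=0$. If $\cA$ is noetherian, then $\rK_n(\cD)=0$ for all $n<0$.
\end{theo}

\begin{theo}[\cite{Efi}, Theorems 0.1, 0.2]\label{Ef}
The realization functor $\Db(\cA)\to\cD$ induces an equivalence $\KH(\cA)\simeq\KH(\cD)$. A d\'evissage induces an equivalence $\KH(\cB)\simeq\KH(\cA)$.
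\end{theo}

The next statement is known, and a sharper bound is given in \cite{Efi}. We include the short proof of the version we need.

\begin{prop}\label{high}
Let $\cD$ be a $k$-dg-category with a bounded t-structure. Then $\NK_n(\cD[s_1,\dots,s_p])=0$ for $n>p$.
\end{prop}

\begin{proof}
For any $k$-dg-category $\cB$, put $\Nil(\cB)=\cB\otimes\Perf_0(\bbA^1)$, where the subscript denotes support. The functor $\iota:\cB\to\Nil(\cB)$, $N\mapsto N\otimes\cO_0$, is split by the forgetful functor. Removing the point $\infty$ from $\bbP^1$ gives a fiber sequence
\[
\rK(\Nil(\cB))\longrightarrow\rK(\cB\otimes\Perf(\bbP^1))\longrightarrow\rK(\cB[t]).
\]
By Beilinson's decomposition, the middle term is $\rK(\cB)\cdot[\cO]\oplus\rK(\cB)\cdot[\cO_\infty]$. The projection to the first summand is restriction to the point $0$, so it vanishes on $\rK(\Nil(\cB))$. The projection to the second summand is a retraction of $\rK(\iota)$. Therefore, naturally in $\cB$,
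\begin{equation}\label{fund}
\NK_n(\cB)\simeq\coker\big(\rK_{n-1}(\cB)\xrightarrow{\ \iota\ }\rK_{n-1}(\Nil(\cB))\big),
\end{equation}
and this group is a natural direct summand of $\rK_{n-1}(\Nil(\cB))$.

Now let $\cA$ be the heart of $\cD$. The t-structure extends to $\Ind(\cD)$ (\cite{AGH}, Proposition 2.13) and then to $k[u]$-modules in $\Ind(\cD)$, where truncations are computed on underlying objects. Inside these modules, $\Nil(\cD)$ is the thick subcategory generated by $\iota(\cD)$. It consists precisely of the modules whose underlying object lies in $\cD$ and on whose homotopy objects $u$ is nilpotent. Indeed, such modules form a thick subcategory containing $\iota(\cD)$, and each of them is a finite extension of shifts of objects of $\iota(\cA)$. So $\Nil(\cD)$ has a bounded t-structure, and $\iota$ is a d\'evissage on hearts.

By Theorem~\ref{BQ} and \eqref{fund}, $\NK_n(\cD)=0$ for $n\ge1$. For $j>1$, \eqref{fund} exhibits $\rN^j\rK_n(\cD)$ as a summand of $\rN^{j-1}\rK_{n-1}(\Nil(\cD))$. By induction on $j$, for all $\cD$ at once, $\rN^j\rK_n(\cD)=0$ whenever $n\ge j\ge1$. Finally, $\NK_n(\cD[s_1,\dots,s_p])$ is a direct sum of groups $\rN^j\rK_n(\cD)$ with $1\le j\le p+1$.
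\end{proof}

\section{Families over the formal disc and residues}

In this section, we define a residue map for a $k$-dg-category $\cD$ and evaluate it on certain symbols. We also show that it factors through a larger category of formal families of objects of $\cD$.

Put $O=k[[y]]$ and $F=k((y))$. For an $O$-linear triangulated dg-category $\cX$, let $\cX_y\subset\cX$ be the thick subcategory generated by the cones $X/y$ of the maps $y:X\to X$. Tensoring $\Perf(O)_y\to\Perf(O)\to\Perf(F)$ with $\cX$ over $O$, we get an exact sequence
\[
\cX_y\longrightarrow\cX\longrightarrow\cX\otimes_OF .
\]
Its boundary map $\partial:\rK_{n+1}(\cX\otimes_OF)\to\rK_n(\cX_y)$ is natural for $O$-linear functors. For $\cX=\cD\otimes O$, forgetting the $O$-action gives a functor $(\cD\otimes O)_y\to\cD$. Composing it with $\partial$, we obtain the \emph{residue}
\[
\Res:\rK_{n+1}(\cD\otimes F)\longrightarrow\rK_n(\cD).
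\]

If $\beta\in\rK_n(\cD[w])$ and $a$ is an element of a commutative $k$-algebra $R$, we write $\beta(a)\in\rK_n(\cD\otimes R)$ for the image of $\beta$ under $w\mapsto a$. The following formula is an instance of Weil reciprocity on the projective line.

\begin{prop}\label{residue}
For $\beta\in\rK_n(\cD[w])$ and $x\in k^\times$,
\[
\Res\big(\beta(1/y)\cdot\{x+y\}\big)=\pm\big(\beta(-1/x)-\beta(0)\big).
\]
\end{prop}

\begin{proof}
Consider $\bbP^1$ with coordinate $y=1/w$, the set $Z=\{0,-x,\infty\}$, and the open subschemes
\[
U=\bbP^1\setminus Z\ \subset\ V=\bbP^1\setminus\{0\}=\Spec k[w].
\]
The function $g=x+y$ is invertible on $U$, and the class in question is the pullback of $\gamma=\beta|_U\cdot\{g\}\in\rK_{n+1}(\cD\otimes\Perf(U))$. The composite of the two maps in the localization sequence
\[
\rK_{n+1}(\cD\otimes\Perf(U))\xrightarrow{(\partial_q)}\bigoplus_{q\in Z}\rK_n(\cD\otimes\Perf_q(\bbP^1))\longrightarrow\rK_n(\cD\otimes\Perf(\bbP^1))
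\]
is zero. Let $r_q\in\rK_n(\cD)$ be the image of $\partial_q\gamma$ under derived global sections. Then $r_0+r_{-x}+r_\infty=0$.

Pullback along $\Spec O\to\bbP^1$ identifies $\Perf_0(\bbP^1)$ with $\Perf(O)_y$, so $r_0$ is the left hand side of the formula. The points $q=-x,\infty$ lie in $V$, where $\beta$ is defined. Multiplication by $\beta$ maps the localization sequence of $U\subset V$ to the same sequence with coefficients in $\cD$. The boundary of $\{g\}$ is the divisor of $g$, so
\[
\partial_q\gamma=\varepsilon\,\ord_q(g)\,\beta\cdot[\cO_q],
\]
with a sign $\varepsilon$ independent of $q$. Thus $r_{-x}=\varepsilon\beta(-1/x)$ and $r_\infty=-\varepsilon\beta(0)$.
\end{proof}

The families that we construct for a heart are given order by order in $y$, and need not be objects of $\cD\otimes O$. We record such a family by its local cohomology along $y=0$.

\begin{defi}
Let $\widehat\cD$ be the full subcategory of $O$-modules $X$ in $\Ind(\cD)$ such that $X\otimes_OF=0$ and $X\otimes_Ok\in\cD$. Let
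\[
\Gamma:\cD\otimes O\longrightarrow\widehat\cD,\qquad\Gamma(X)=\fib(X\to X\otimes_OF)=X\otimes_O(F/O)[-1].
\]
\end{defi}

\begin{lemm}\label{hat}
The category $\widehat\cD$ is an essentially small $O$-linear triangulated dg-category. The functor $\Gamma$ is $O$-linear and restricts to an equivalence $(\cD\otimes O)_y\simeq\widehat\cD_y$.
\end{lemm}

\begin{proof}
The two conditions define a thick subcategory, which is therefore stable under the action of $\Perf(O)$. The functor $\Gamma$ is the tensor product with a complex of $O$-modules, and it lands in $\widehat\cD$ because $\Gamma(X)\otimes_Ok\simeq X\otimes_Ok$.

For $X\in\widehat\cD$, the module $X/y$ is the object $N=X\otimes_Ok$ of $\cD$ with $O$ acting through $k$. So $X/y\simeq(N\otimes O)/y$. Every $N\in\cD$ occurs in this way, for $X=\Gamma(N\otimes O)$. Hence $\widehat\cD_y$ and $(\cD\otimes O)_y$ are the same subcategory of $O$-modules in $\Ind(\cD)$, and $\Gamma$ is the identity on it. Lastly, $X\simeq\colim_m\fib(y^m:X\to X)$ is a countable colimit of objects of this subcategory, so $\widehat\cD$ is essentially small.
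\end{proof}

\section{Infinitesimal automorphisms of the ground field}

In this section, we isolate the property of a dg-category on which the proof depends. We verify it for categories of countable type and then for the derived categories of their exact subcategories.

\begin{defi}\label{deformable}
A $k$-dg-category $\cD$ is \emph{deformable} if it is the colimit of a filtered system of $\bbQ$-linear triangulated dg-categories $\cD_i$ with the following property. For each $i$ there are an element $x\in k^\times$ and a $\bbQ$-linear functor $\Theta:\cD\to\widehat\cD$ such that the square of $\bbQ$-linear functors
\begin{equation}\label{square}
\begin{CD}
\cD_i[z^{\pm1}] @>{z\mapsto x}>> \cD\\
@V{z\mapsto x+y}VV @VV{\Theta}V\\
\cD\otimes O @>{\Gamma}>> \widehat\cD
\end{CD}
\end{equation}
commutes up to equivalence. Here both functors out of $\cD_i[z^{\pm1}]$ factor through $\cD[z^{\pm1}]=\cD\otimes k[z^{\pm1}]$.
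\end{defi}

In other words, $\Theta$ sends the objects coming from $\cD_i$ to constant families, but moves the scalar $x$ to $x+y$.

\begin{lemm}\label{field}
Let $k$ be uncountable and $\cC$ of countable type. Then there are a subfield $k_0\subset k$ and a $k_0$-dg-category $\cC_0$ such that
\begin{equation}\label{star}
\cC\simeq\Perf(\cC_0\otimes_{k_0}k)\quad\text{and}\quad\operatorname{trdeg}(k/k_0)=\infty .
\end{equation}
\end{lemm}

\begin{proof}
Let $\cB$ be the full dg-subcategory on the given generators. Let $\cB_1\subset\cB$ be the dg-subcategory with the same objects generated by cocycles representing a basis of the cohomology. Given $\cB_m$, choose a basis of the space of its cocycles that are coboundaries in $\cB$, and let $\cB_{m+1}$ be generated by $\cB_m$ and primitives of these cocycles. The union of the $\cB_m$ is quasi-equivalent to $\cB$, and its Hom-complexes have at most countable dimension. Choose homogeneous bases in them. The coordinates of the identities and the structure constants of the differential and of the composition generate a countable subfield $k_0$, over which this union is defined.
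\end{proof}

For the rest of the section we fix $\cC$ as in \eqref{star}. For a commutative $k_0$-algebra $R$ put $\cC_R=\Perf(\cC_0\otimes_{k_0}R)$. Then $\cC=\colim\cC_{k_1}$, where $k_1$ runs through the subfields of $k$ that are finitely generated over $k_0$.

Given such a $k_1$, choose $x\in k$ transcendental over $k_1$. Since the characteristic is $0$, there is a derivation $\delta$ of $k$ with $\delta(k_1)=0$ and $\delta(x)=1$. Its exponential
\[
\sigma:k\longrightarrow O,\qquad\sigma(a)=\sum_{m\ge0}\frac{\delta^m(a)}{m!}\,y^m,
\]
is a ring homomorphism with
\begin{equation}\label{sigma}
\sigma(a)\equiv a\pmod y\ \ (a\in k),\qquad\sigma(a)=a\ \ (a\in k_1),\qquad\sigma(x)=x+y .
\end{equation}
Extension of scalars along $\sigma$ is a $k_1$-linear functor $\sigma^*:\cC\to\cC_O=\cC\otimes O$. In the last identification, and everywhere below, $O$ is a $k$-algebra in the standard way.

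\begin{prop}\label{defC}
The category $\cC$ is deformable.
\end{prop}

\begin{proof}
Take the system $\cC_{k_1}$ and put $\Theta=\Gamma\circ\sigma^*$. The square \eqref{square} commutes because, by \eqref{sigma}, the composite
\[
k_1[z^{\pm1}]\xrightarrow{z\mapsto x}k\xrightarrow{\ \sigma\ }O
\]
is the $k_1$-algebra map sending $z$ to $x+y$.
\end{proof}

The next proposition is the main observation of the paper. The functor $\Db(\cE)\to\cC$ need not be fully faithful, so $\Theta$ has to be constructed anew.

\begin{prop}\label{defE}
For every exact subcategory $\cE\subset\cC$, the category $\cD=\Db(\cE)$ is deformable. Moreover, the functors $\Theta$ can be chosen so that $\Theta(M)\otimes_Ok\simeq M$ for all $M\in\cE$.
\end{prop}

\begin{proof}
We proceed in four steps.

\emph{Step 1: the filtered system.} Let $\cE_{k_1}\subset H^0(\cC_{k_1})$ consist of the objects $M$ whose base change $M_k$ lies in $\cE$. It is closed under extensions. It has no negative Ext-groups, because $\Hom(M_k,N_k[i])=\Hom(M,N[i])\otimes_{k_1}k$. So it is an exact subcategory. Every object, morphism and distinguished triangle of $H^0(\cC)$ comes from some $\cC_{k_1}$. Hence $\cE$ is the filtered colimit of the exact categories $\cE_{k_1}$. A bounded complex, together with the conflations witnessing its acyclicity, involves only finitely many objects and morphisms. It follows that $\cD=\colim\Db(\cE_{k_1})$. We now fix $k_1$, and choose $x$ and $\sigma$ as in \eqref{sigma}.

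\emph{Step 2: the deformation stays in $\cE$.} For $M\in\cC$ and an $O$-module $T$ of finite length, let $M(T)\in H^0(\cC)$ be the object underlying $\sigma^*M\otimes_OT$. This is an additive functor of both arguments. It is triangulated in $M$. It is $k$-linear in $T$, and sends short exact sequences of modules to distinguished triangles. By the first property in \eqref{sigma}, $M(O/y)\simeq M$. Induction on the length of $T$ now shows that $M(T)\in\cE$ whenever $M\in\cE$.

Put $M_m=M(y^{-m}O/O)$ for $m\ge1$. We obtain exact functors $\cE\to\cE$, $M\mapsto M_m$, with natural $k$-algebra maps $O/y^m\to\operatorname{End}_\cE(M_m)$ and natural $O$-linear transition maps $M_m\to M_{m+1}$. The exact sequences
\[
0\to y^{-1}O/O\to y^{-m-1}O/O\xrightarrow{\ y\ }y^{-m}O/O\to0
\]
give conflations in $\cE$,
\begin{equation}\label{confl}
M_1\longrightarrow M_{m+1}\xrightarrow{\ y\ }M_m ,
\end{equation}
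which are compatible with the transition maps. All these data live in the ordinary category $\cE$, so they can be applied termwise to complexes.

\emph{Step 3: the functor $\Theta$.} We compute Hom-complexes of $\cD$ in the dg-quotient, which receives a strict $k$-linear dg-functor from $\Ch(\cE)$. For $M^\bullet\in\Ch(\cE)$, the formula
\[
L(M^\bullet)(N)=\colim_m\Hom_\cD(N,M^\bullet_m)
\]
defines a dg-module with an $O$-action, that is, an $O$-module in $\Ind(\cD)$. The assignment $L$ is a $\bbQ$-linear dg-functor. Each functor $M\mapsto M_m$ is exact, so $L$ sends acyclic complexes to acyclic modules. Hence it descends to $\cD$.

Let $M\in\cE$. Since $y^m$ annihilates $M_m$, we have $L(M)\otimes_OF=0$. The conflations \eqref{confl} are fiber sequences in $\cD$, and their colimit over $m$ is a fiber sequence
\[
M_1\longrightarrow L(M)\xrightarrow{\ y\ }L(M).
\]
Put $\Theta=L[-1]$. Then $\Theta(M)\otimes_Ok\simeq M_1\simeq M$, so $\Theta(M)\in\widehat\cD$. Since $\cE$ generates $\cD$ and $\widehat\cD$ is thick, we get a $\bbQ$-linear functor $\Theta:\cD\to\widehat\cD$.

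\emph{Step 4: the square.} Let $M\in\cE_{k_1}$. As $\sigma$ is the identity on $k_1$, there is a natural isomorphism $\sigma^*(M_k)\simeq M\otimes_{k_1}O=M_k\otimes O$. Under it, $\sigma^*$ takes multiplication by $x$ to multiplication by $\sigma(x)=x+y$. Thus there are isomorphisms in $\cE$
\[
(M_k)_m\simeq M_k\otimes_k(y^{-m}O/O),
\]
which are natural in $M$, are $O$-linear, commute with the transition maps, and take the endomorphism induced by $x\cdot\mathrm{id}_{M_k}$ to multiplication by $x+y$. Applying them termwise, we get
\[
L(M_k^\bullet)(N)\simeq\Hom_\cD(N,M_k^\bullet)\otimes_k(F/O).
\]
This is an isomorphism of dg-functors on $\Ch(\cE_{k_1})\otimes_\bbQ\bbQ[z^{\pm1}]$, where $z$ acts as $L(x)$ on the left and as $x+y$ on the right. The right hand side is $\Gamma(M_k^\bullet\otimes O)[1]$. So the two composites in \eqref{square} agree on $\Ch(\cE_{k_1})[z^{\pm1}]$. They therefore agree on its quotient $\Db(\cE_{k_1})[z^{\pm1}]$.
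\end{proof}

\section{K-regularity and the theorem of the heart}\label{secproof}

In this section, we combine the deformations with the residue formula and prove the main theorems. The substitution $t\mapsto t/y$ used below is one of the homothety operators on Nil-groups (see \cite{Wei}).

\begin{theo}\label{shift}
Let $\cD$ be deformable, and write $s=(s_1,\dots,s_p)$. For every nonzero $\xi\in\NK_n(\cD[s])$ there is $x\in k^\times$ such that $\xi\cdot\{x\}\in\NK_{n+1}(\cD[s])$ is nonzero.
\end{theo}

\begin{proof}
We view $\xi=\xi(t)$ as an element of $\rK_n(\cD[s,t])$ with $\xi(0)=0$. It is the image of some $\xi_i\in\rK_n(\cD_i[s,t])$. Let $x$ and $\Theta$ be attached to this $i$ by Definition~\ref{deformable}. We assume that $\xi\cdot\{x\}=0$ and show that $\xi=0$.

Tensor the square \eqref{square} with $\bbQ[s,t]$, and follow the class
\[
\xi_i\cdot\{z\}\in\rK_{n+1}(\cD_i[z^{\pm1}][s,t])
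\]
around it. The top arrow sends it to $\xi\cdot\{x\}=0$. The left arrow sends it to
\[
\eta=\xi(t)\cdot\{x+y\}\in\rK_{n+1}((\cD\otimes O)[s,t]).
\]
Hence $\Gamma(\eta)=0$ in $\rK_{n+1}(\widehat\cD[s,t])$.

For any $O$-linear category $\cX$, the $O[s]$-algebra map $O[s,t]\to F[s,t]$ with $t\mapsto t/y$ induces a functor $\tau:\cX[s,t]\to(\cX\otimes_OF)[s,t]$. Both $\tau$ and $\partial$ are natural for the $O$-linear functor $\Gamma$, so we have a commutative square
\[
\begin{CD}
\rK_{n+1}((\cD\otimes O)[s,t]) @>{\partial\circ\tau}>> \rK_n((\cD\otimes O)_y[s,t])\\
@V{\Gamma}VV @VV{\Gamma}V\\
\rK_{n+1}(\widehat\cD[s,t]) @>{\partial\circ\tau}>> \rK_n(\widehat\cD_y[s,t]) .
\end{CD}
\]
The right arrow is an isomorphism by Lemma~\ref{hat}. Therefore $\partial\tau(\eta)=0$, and in particular
\[
\Res\big(\xi(t/y)\cdot\{x+y\}\big)=0\quad\text{in }\rK_n(\cD[s,t]).
\]

Now apply Proposition~\ref{residue} to the category $\cD[s,t]$ and the class $\beta=\xi(tw)\in\rK_n(\cD[s,t][w])$. Since $\beta(0)=\xi(0)=0$, the residue above equals $\pm\xi(-t/x)$. The substitution $t\mapsto-t/x$ is an automorphism of $k[s,t]$, so $\xi=0$.
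\end{proof}

Theorem~\ref{descend} follows at once from Theorem~\ref{shift}, Lemma~\ref{field} and Propositions~\ref{defC} and~\ref{defE}.

\begin{coro}\label{regular}
A deformable dg-category which admits a bounded t-structure is K-regular. In particular, if $\cC$ satisfies \eqref{star}, then every abelian subcategory of $\cC$ is K-regular.
\end{coro}

\begin{proof}
Fix $p$. The groups $\NK_n(\cD[s_1,\dots,s_p])$ vanish for $n>p$ by Proposition~\ref{high}. By Theorem~\ref{shift} and descending induction, they vanish for all $n$. For the second statement, use Proposition~\ref{defE} and the standard t-structure on the bounded derived category.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, a)--c)]
By Lemma~\ref{field}, $\cC$ satisfies \eqref{star}. Part b) follows from Proposition~\ref{defC} and Corollary~\ref{regular}. For a), consider the square induced by the realization functor:
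\[
\begin{CD}
\rK(\cA) @>>> \rK(\cC)\\
@VVV @VVV\\
\KH(\cA) @>>> \KH(\cC) .
\end{CD}
\]
The vertical maps are equivalences by b), and the bottom map is an equivalence by Theorem~\ref{Ef}. Hence so is the top one.

For c) we use the standard specialization and transfer argument. Let $\alpha\in\rK_{-1-r}(\cC)$ with $r\ge0$. It comes from some $\alpha_1\in\rK_{-1-r}(\cC_{k_1})$. Choose $x_1,\dots,x_r\in k$ algebraically independent over $k_1$, and put $E=k_1(x_1,\dots,x_r)$. The class
\[
\gamma=\alpha_1\cdot\{x_1\}\cdots\{x_r\}\in\rK_{-1}(\cC_E)
\]
dies in $\rK_{-1}(\cC)$, which is zero by Theorem~\ref{AGH}. It therefore dies in $\rK_{-1}(\cC_R)$ for some finitely generated $E$-subalgebra $R\subset k$. So it dies over the residue field $E'$ of a maximal ideal of $R$, and $E'$ is finite over $E$. Extension followed by restriction of scalars is multiplication by $[E':E]$, hence $[E':E]\,\gamma=0$. The successive residues at $x_r=0,\dots,x_1=0$ send $\gamma$ to $\pm\alpha_1$. Thus $\alpha_1$ is torsion, and so is $\alpha$.
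\end{proof}

\section{Some examples and applications}

Throughout this section, $k$ is uncountable.

\subsection{Hearts on algebraic varieties}

The following statement contains part d) of Theorem~\ref{main}.

\begin{coro}\label{varieties}
Let $X$ be a separated $k$-scheme of finite type, and let $\cA$ be the heart of any bounded t-structure on $\Db\Coh(X)$. Then $\rK(\cA)$ is equivalent to the G-theory spectrum of $X$, and $\rK_n(\cA)=0$ for all $n<0$. The same vanishing holds for the heart of any bounded t-structure on a semiorthogonal component of $\Db\Coh(X)$.
\end{coro}

\begin{proof}
The category $\Db\Coh(X)$ has a generator (\cite{Rou}, Theorem 7.38). Its Ext-groups have at most countable dimension: this holds for finitely generated modules over a finitely generated commutative algebra, and the general case follows from a finite affine cover. A semiorthogonal component is generated by the projection of the generator. So all these categories are of countable type, and Theorem~\ref{main} a) applies. The spectrum $\rK(\Db\Coh(X))$ is connective by Theorem~\ref{AGH}, applied to the standard t-structure. The K-theory of a component is a direct summand of it.
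\end{proof}

The same argument shows that if a category of countable type has one bounded t-structure with noetherian heart, then Schlichting's conjecture holds for the hearts of all its bounded t-structures.

\begin{remar}\label{wild}
Let $S\subset\bbP^1(\bbC)$ be any subset. The torsion sheaves supported in $S$ form a torsion class in $\Coh(\bbP^1)$, and tilting at it gives a bounded t-structure from which $S$ can be recovered. Suppose that $S$ and its complement are both uncountable. For a countable subfield $k_1$, the group $\operatorname{Aut}(\bbC/k_1)$ acts transitively on the points transcendental over $k_1$, so it does not preserve this t-structure. Thus, already on the projective line, a heart need not be defined over any countable subfield. By Proposition~\ref{defE}, it is nevertheless preserved by infinitesimal automorphisms.
\end{remar}

\subsection{D\'evissage and localization}

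Burklund and Levy ask whether the theorem of the heart and d\'evissage extend to negative K-theory (\cite{BL}, Question 3.16). In general d\'evissage also fails \cite{Efi}. In our setting it holds, and so does Quillen's localization theorem.

\begin{coro}
Let $\cA$ be an abelian subcategory of a $k$-dg-category of countable type.

a) Let $\cB$ be an abelian subcategory of another such dg-category. Then every d\'evissage $\cB\to\cA$ induces an equivalence $\rK(\cB)\simeq\rK(\cA)$.

b) For every Serre subcategory $\cB\subset\cA$, the sequence
\[
\rK(\cB)\longrightarrow\rK(\cA)\longrightarrow\rK(\cA/\cB)
\]
is a fiber sequence of nonconnective spectra, and $\cA/\cB$ is K-regular.
\end{coro}

\begin{proof}
In both parts $\cA$ and $\cB$ are K-regular by Corollary~\ref{regular}. So a) follows from Theorem~\ref{Ef}.

For b), let $\cD'\subset\cD=\Db(\cA)$ be the thick subcategory of complexes with cohomology in $\cB$. The sequence $\cD'\to\cD\to\Db(\cA/\cB)$ is exact (\cite{Miy}, Theorem 3.2). We claim that $\cD'$ is deformable. It is the colimit of its preimages in the categories $\Db(\cA_{k_1})$ from the proof of Proposition~\ref{defE}. The formula $X\simeq\colim_m\fib(y^m)$ identifies $\widehat{\cD'}$ with the full subcategory of those $X\in\widehat\cD$ for which $X\otimes_Ok\in\cD'$. Since $\Theta(M)\otimes_Ok\simeq M$ for $M\in\cB$, and $\cB$ generates $\cD'$, the functors $\Theta$ map $\cD'$ to $\widehat{\cD'}$. The squares \eqref{square} then restrict to these full subcategories, which proves the claim.

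The category $\cD'$ has a bounded t-structure with heart $\cB$, so it is K-regular by Corollary~\ref{regular}. By Theorem~\ref{Ef}, $\rK(\cB)\to\rK(\cD')$ is an equivalence. Both assertions now follow from the exact sequence above and its polynomial extensions.
\end{proof}

\subsection{Obstructions to t-structures}

In \cite{AGH}, nonzero groups $\rK_n$ with $n\le-2$ are used to exclude t-structures with noetherian heart. Parts b) and c) of Theorem~\ref{main} give obstructions that apply to all hearts.

\begin{coro}
Let $B$ be a $k$-dg-algebra whose cohomology has at most countable dimension. Suppose that $\rK_n(B)\otimes\bbQ\ne0$ for some $n<0$, or that $\NK_n(B)\neq0$ for some $n\in\bbZ$. Then $\Perf(B)$ has no bounded t-structure.
\end{coro}

\begin{remar}
Countability was used only through \eqref{star}, so parts a)--c) of Theorem~\ref{main} hold for any dg-category satisfying that condition. Some condition is necessary: by Efimov's examples (\cite{Efi}, Section 7), part a) fails for general $\bbC$-dg-categories.

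The method does not cover fields of finite transcendence degree over $\bbQ$, or perfect fields of positive characteristic, since these have too few derivations. It also does not decide whether the torsion groups in Theorem~\ref{main} c) can be nonzero. So for general categories of countable type we obtain Conjecture C integrally, but Conjectures A and B only rationally.
\end{remar}

\end{document}
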